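\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{defi}{Definition}
\newtheorem{example}{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}

\title{Endpoint Fourier restriction for complex polynomial curves\\ with the optimal dependence on the degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the best constant in the affine restriction inequality for polynomial curves $\gamma:\C\to\C^d$ of degree at most $N$ is comparable to $N^{1/q}$, where $L^q$ is the target space on the curve. This holds in the whole range of exponents and, for $d\ge3$, at the restricted strong type endpoint. The upper bound extends to all complex algebraic curves. It sharpens a theorem of de Dios Pont \cite{dD}.

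We also prove the endpoint inequality for all convex curves in $\R^d$, $d\geq 3$, with a constant depending only on $d$. This is a higher-dimensional counterpart of a theorem of Sj\"olin \cite{Sj}.
\end{abstract}

\tableofcontents

\section{Introduction}

Drury \cite{Dr} proved the sharp $L^p\to L^q$ restriction estimates for curves in $\R^d$ whose torsion does not vanish. When the torsion may vanish, one replaces arclength by affine arclength and asks for the same estimates, uniformly over a large family of curves.

Sj\"olin \cite{Sj} obtained such estimates for all convex plane curves. Stovall \cite{St} obtained them for real polynomial curves of bounded degree, using a Jacobian inequality of Dendrinos and Wright \cite{DW}. De Dios Pont \cite{dD} extended her theorem to complex polynomial curves. In the last two results the constant is an unspecified function of the degree. Here we determine the order of growth of that function, up to and including the endpoint.

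\subsection{The affine measure on a complex curve}

Throughout the paper
\[
D=\frac{d(d+1)}2,\qquad Q=D+1,\qquad p_d=Q'=\frac{d^2+d+2}{d^2+d}.
\]
For a curve $\gamma$ with $d$ components we write
\[
L_\gamma=\det(\gamma',\dots,\gamma^{(d)}),\qquad
J_\gamma(z_1,\dots,z_d)=\det(\gamma'(z_1),\dots,\gamma'(z_d)),\qquad
v(z)=\prod_{i<j}(z_j-z_i).
\]
The affine measure is $d\lambda=|L_\gamma|^{1/D}dt$ for a real curve. For a holomorphic curve it is $d\lambda=|L_\gamma|^{2/D}dz$, where $dz$ is area. This does not depend on the holomorphic parameter, so it is defined for a meromorphic curve on any Riemann surface. We identify $\C^d$ with $\R^{2d}$, and define the extension operator by
\[
\E f(x)=\int e^{2\pi i x\cdot\gamma}f\,d\lambda .
\]

\subsection{The restriction problem}

Our starting point is the following result.

\begin{thm}[de Dios Pont \cite{dD}]\label{thm:old}
Let $p'=Dq$ and $q>p_d$. Every polynomial curve $\gamma:\C\to\C^d$ of degree at most $N$ satisfies $\|\hat f\circ\gamma\|_{L^q(\lambda)}\le C_{N,d,p}\|f\|_{L^p}$.
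\end{thm}

We prove the following. Polynomial curves are the case of the Riemann sphere, for which $g=0$.

\begin{thm}\label{thm:main}
Let $S$ be a compact connected Riemann surface of genus $g$. Let $\gamma=(\gamma_1,\dots,\gamma_d)$, where each $\gamma_k$ is meromorphic on $S$ with at most $N$ poles, counted with multiplicity.
\begin{enumerate}
\item[(a)] If $d\ge2$, $p'=Dq$ and $p_d<q<\infty$, then
\[
\|\hat f\circ\gamma\|_{L^q(\lambda)}\le C_{d,p}\,(N+g)^{1/q}\,\|f\|_{L^p(\C^d)}.
\]
\item[(b)] If $d\ge3$, then
\[
\|\hat f\circ\gamma\|_{L^{p_d}(\lambda)}\le C_d\,(N+g)^{1/p_d}\,\|f\|_{L^{p_d,1}(\C^d)}.
\]
\end{enumerate}
For polynomial curves of degree at most $N$, with $N\ge d$, the factors $N^{1/q}$ and $N^{1/p_d}$ are optimal up to constants independent of $N$.
\end{thm}

The last assertion is immediate. The curve $(z^m,z^{2m},\dots,z^{dm})$, with $m=\lfloor N/d\rfloor$, covers the moment curve $m$ times. Its best constant is therefore $m^{1/q}$ times that of the moment curve.

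The range is also optimal. Wright \cite{Wr} showed that, for the complex moment curve, the extension of a bump function lies in $L^s$ only when $s>Q$. In particular $L^{p_d,1}$ cannot be replaced by $L^{p_d}$ in (b). We do not claim that the dependence on $g$ is optimal. We make no endpoint claim for $d=2$, where the real analogue is false \cite{BCSS}.

By duality, (b) is equivalent to the estimate that we shall prove:
\begin{equation}\label{eq:dual}
\|\E f\|_{L^{Q,\infty}}^Q\le C_d\,(N+g)^{D}\,\|f\|_{L^Q(\lambda)}^Q .
\end{equation}

Endpoint estimates go back to Bak, Oberlin and Seeger \cite{BOS1,BOS3}. They treated nondegenerate, monomial and simple polynomial curves in $\R^d$, and asked about general polynomial curves. Bak and Ham \cite{BH} proved the endpoint for $(z,\dots,z^{d-1},z^N)$, and for $(z,z^2,\phi(z))$ with $\phi$ a polynomial. Meade \cite{Me} studied general polynomial curves in $\C^3$.

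The thesis \cite{dDthesis} decomposes polynomial curves over local fields into boundedly many perturbed monomial curves. According to its abstract, which is our only source for it, it obtains the uniform endpoint estimate for real curves and uniform estimates over $\C$ and $\mathbb Q_p$. We therefore claim no priority for endpoint bounds for polynomial curves with an unspecified constant $C_{N,d}$. To our knowledge, for $d\geq3$ the optimal dependence on $N$ is new for every exponent in Theorem \ref{thm:main}, as is the extension to algebraic curves. Part (a) for $d=2$ is the classical argument with the constants recorded.

\subsection{Real curves}

Over $\R$ the curve need not be algebraic. For $\gamma\in C^d(I;\R^d)$ put $W_k=\det(\gamma_i^{(j)})_{1\le i,j\le k}$.

\begin{thm}\label{thm:real}
Let $d\ge3$ and let $I$ be an open interval. If $W_1W_2\cdots W_d$ has fewer than $N$ zeros in $I$, then
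\[
\|\hat f\circ\gamma\|_{L^{p_d}(\lambda)}\le C_d\,N^{1/p_d}\,\|f\|_{L^{p_d,1}(\R^d)}.
\]
\end{thm}

Interpolation then gives the whole Drury range, with the factor $N^{1/q}$. The theorem covers the following families.
\begin{itemize}
\item \emph{Convex curves}, with a constant depending only on $d$. By this we mean that $\xi\cdot\gamma'$ has at most $d-1$ zeros, counted with multiplicity, for each $\xi\ne0$. Indeed, fix $a\in I$ and choose linear coordinates in which $\gamma_k'$ vanishes to order $d-k$ at $a$. A zero of $W_k$ to the right of $a$ would give a function $\xi\cdot\gamma'$ with $d$ zeros. So the theorem applies to the right of $a$, and we let $a\to\inf I$.
\item \emph{Simple curves} $(t,\dots,t^{d-1},\phi(t))$, assuming only that $\phi^{(d)}\neq0$. The uniform results of \cite{BOS2,Ob2} need further conditions on $\phi$. Some limit on oscillation is necessary; see \cite{CFW}.
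\item \emph{Polynomial curves} of degree at most $N$, with constant $C_dN^{1/p_d}$. This is optimal, as one sees by composing the moment curve with a Chebyshev polynomial.
\end{itemize}

\subsection{Outline of the work}

The proof of \eqref{eq:dual} has three steps. It uses neither Theorem \ref{thm:old} nor the geometric lemma of \cite{dD}.
\begin{enumerate}
\item We cut $S$ into tiles, on each of which $\gamma$ is close to an affine image of the moment curve. There may be infinitely many tiles. However, only about $N+g$ of them can resemble one another (Section \ref{sec:partition}).
\item On one tile we prove a restricted weak type estimate. We also show that most of each level set comes from Knapp examples (Section \ref{sec:local}).
\item Knapp examples that do not resemble one another overlap very little. So at most points only about $N+g$ pieces contribute (Section \ref{sec:orth}).
\end{enumerate}
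Theorem \ref{thm:real} is proved in Section \ref{sec:real}, from a Jacobian inequality valid for all convex curves.

Several ideas are borrowed. The estimation of $d$-fold products through the Jacobian $J_\gamma$ is used in \cite{Ch,Dr}. Comparison with model curves is the strategy of \cite{dD}. The iterated integral representation of a curve goes back to P\'olya \cite{Po} and is central in \cite{DW}. Lemma \ref{lem:greedy} is a form of the broad--narrow argument of Bourgain and Guth \cite{BG}, which was applied to curves in \cite{HL}. Summing pieces by means of multilinear decay follows \cite{Ch,St}.

\subsection{Notation}

Implicit constants depend only on $d$, and also on $p$ in the proof of Theorem \ref{thm:main}(a). Matrices carry the operator norm. We write $\mathbb D(z,r)$ for an open disc. In Sections \ref{sec:partition} and \ref{sec:analysis} we put $n=N+g$.

\section{The partitioning lemma}\label{sec:partition}

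We may assume $L_\gamma\not\equiv0$, so that $1,\gamma_1,\dots,\gamma_d$ are linearly independent. Then the slope
\[
u=d\gamma_2/d\gamma_1
\]
is a nonconstant meromorphic function on $S$. We use it as the local coordinate.

\begin{defi}
A \emph{square} $\theta$ on $S$ is a dyadic square of the $u$-plane, with center $u_\theta$ and side $\ell_\theta$, together with a holomorphic branch of $u^{-1}$ on $\mathbb D(u_\theta,2\ell_\theta)$. We identify $\theta$ with its image in $S$. Its dyadic subsquares inherit the branch.
\end{defi}

\begin{thm}\label{thm:partition}
Let $\Box$ be a dyadic square in $\C$. Up to a null set, $u^{-1}(\Box)$ is a disjoint union of squares, called \emph{tiles}, with the following properties. To each subsquare $\theta$ of a tile $\Delta$ is attached an invertible lower triangular matrix $A_\theta$. Write $w=(u-u_\theta)/\ell_\theta$ and
\[
\gamma=\gamma(u_\theta)+A_\theta\Gamma_\theta(w).
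\]
\begin{enumerate}
\item[(i)] $\Gamma_\theta'(0)=e_1$, and $|\Gamma_\theta'(w)|+|\Gamma_\theta''(w)|\lesssim(1+|w|)^{d-1}$ on $\Delta$.
\item[(ii)] $|J_{\Gamma_\theta}/(c_dv)-1|\le1/10$ on $\Delta^d$, where $c_d=\prod_{k<d}1/k!$. Moreover
\[
|\det A_\theta|\sim(\ell_\theta/\ell_\Delta)^D|\det A_\Delta|,\qquad
d\lambda\sim|\det A_\theta|^{2/D}dw\quad\text{on }\Delta .
\]
\item[(iii)] For each $\theta$ and each $R\ge2$, at most $O(n(\log R)^{d+1})$ tiles contain a square $\theta'$ with
\[
\|A_\theta^{-1}A_{\theta'}\|\le R\quad\text{and}\quad \|A_{\theta'}^{-1}A_\theta\|\le R.
\]
\end{enumerate}
\end{thm}

\begin{example}
For $\gamma=(z^m,\dots,z^{dm})$ with $m\geq 2$ we have $u=2z^m$. The tiles constructed below are the $m$ lifts of a Whitney decomposition about $u=0$. There may thus be infinitely many tiles, and the factor $n$ in (iii) cannot be improved.
\end{example}

\subsection{Preliminaries}

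In this subsection primes denote $d/du$. Put $\gamma_k^{[0]}=\gamma_k$ and, recursively,
\[
\phi_j=\big(\gamma_j^{[j-1]}\big)',\qquad
\gamma_k^{[j]}=\big(\gamma_k^{[j-1]}\big)'/\phi_j\qquad(1\le j\le k\le d).
\]
At each step the functions $1,\gamma_j^{[j-1]},\dots,\gamma_d^{[j-1]}$ are linearly independent, so $\phi_j\not\equiv0$. Note that $\gamma_k^{[k]}=1$, $\gamma_2^{[1]}=u$ and $\phi_2=1$.

If a nonconstant meromorphic function $F$ has degree $m$, then $dF$ has at most $2m$ poles and at most $2m+2g-2$ zeros. Hence $u,\phi_1,\dots,\phi_d$ have degree $O(n)$. Let $e_z$ be the local degree of $u$ at $z\in S$. The Riemann--Hurwitz formula gives $\sum_z(e_z-1)\lesssim n$.

Fix a small $\epsilon=\epsilon(d)>0$. Call a square $\theta$ \emph{good} if each $\phi_j$ is finite and nonzero at $u_\theta$, and
\[
|\phi_j/\phi_j(u_\theta)-1|\le\epsilon\quad\text{on }\mathbb D(u_\theta,2\ell_\theta).
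\]
The tiles are the maximal good squares lying over $\Box$. Two squares on $S$ are either nested or have disjoint interiors. All but finitely many points of $S$ lie in arbitrarily small good squares. So the tiles partition $u^{-1}(\Box)$ up to a null set.

\subsection{Model case: a single tile}

\begin{proof}[Proof of (i) and (ii)]
Let $\theta\subset\Delta$. The identities $(\gamma_k^{[j-1]})'=\phi_j\gamma_k^{[j]}$ and $\gamma_k^{[k]}=1$ show, by descending induction on $j$, that each $\gamma_k^{[j]}$ is holomorphic on $\mathbb D(u_\Delta,2\ell_\Delta)$. Integrating them from $u_\theta$ gives $\gamma=\gamma(u_\theta)+A_\theta\Gamma_\theta(w)$, where
\begin{equation}\label{eq:A}
(A_\theta)_{kj}=\ell_\theta^{\,j}\,\big(\gamma_k^{[j]}\phi_1\cdots\phi_j\big)(u_\theta)\quad(j\le k),\qquad (A_\theta)_{kj}=0\quad(j>k),
\end{equation}
and
\[
\Gamma_{\theta,j}(w)=\int_0^w\tilde\phi_1(s_1)\int_0^{s_1}\tilde\phi_2(s_2)\cdots\int_0^{s_{j-1}}\tilde\phi_j(s_j)\,ds_j\cdots ds_1 .
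\]
Here $\tilde\phi_j(s)=\phi_j(u_\theta+\ell_\theta s)/\phi_j(u_\theta)=1+O(\epsilon)$ on the whole disc of $\Delta$. This gives the assertions about $\Gamma_\theta'$. Cauchy's estimate on unit discs gives the bound for $\Gamma_\theta''$.

For (ii), first let $\theta=\Delta$. Then $\Gamma_\Delta$ is within $O(\epsilon)$ of $\mu(w)=(w^k/k!)_{k\le d}$ on $|w|<2$. The quotient $J_{\Gamma_\Delta}/v$ is the determinant of the divided differences $\Gamma_\Delta'[w_1,\dots,w_j]$, $1\le j\le d$. By Cauchy's formula these are within $O(\epsilon)$ of those of $\mu'$ when all $|w_i|\le1$. Since $J_\mu=c_dv$, we obtain $J_{\Gamma_\Delta}/(c_dv)=1+O(\epsilon)$.

In the variable $u$ this says that $J_\gamma/(c_dv)=(1+O(\epsilon))\,\ell_\Delta^{-D}\det A_\Delta$ on $\Delta^d$. By \eqref{eq:A},
\[
\ell_\theta^{-D}\det A_\theta=\prod_{k=1}^d(\phi_1\cdots\phi_k)(u_\theta)=(1+O(\epsilon))\,\ell_\Delta^{-D}\det A_\Delta .
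\]
This proves the first two claims of (ii) for every $\theta$. Letting the points coalesce gives $|L_{\Gamma_\theta}-1|\le1/10$, and hence the third.
\end{proof}

\subsection{Counting the tiles}

We use Schottky's theorem in the following form. If $F$ is holomorphic on the unit disc, omits $0$ and $1$, and $|F(0)|\le2$, then $|F|$ is bounded on $\mathbb D(0,1/2)$ by an absolute constant.

\begin{lemma}\label{lem:schottky}
Fix a side length $\ell$ and integers $k_1,\dots,k_d$. There are $O(n)$ tiles $\Delta$ of side $\ell$ such that $2^{k_j}\le|\phi_j(u_\Delta)|<2^{k_j+1}$ for all $j$.
\end{lemma}

\begin{proof}
At most $\deg u$ tiles lie over the whole of $\Box$, so assume that $\ell$ is smaller than the side of $\Box$. Let $P\subset S$ consist of the ramification points of $u$, and of the points where some nonconstant $\phi_j$ takes one of the values $0,\infty,2^{k_j}$. Then $\sum_{z\in P}e_z\lesssim n$.

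Let $\Lambda=\Lambda(d)$ be large. Given a tile $\Delta$ as in the statement, let $U$ be the component of $u^{-1}(\mathbb D(u_\Delta,\Lambda\ell))$ containing it. We claim that $U$ meets $P$. Otherwise $u$ maps $U$ bijectively onto the disc, and Schottky's theorem applies to each nonconstant $\phi_j/2^{k_j}$. Cauchy's estimate then gives $\phi_j/\phi_j(u_\Delta)=1+O(1/\Lambda)$ on $\mathbb D(u_\Delta,5\ell)$. So the dyadic parent of $\Delta$ is good, which contradicts maximality.

Let $e$ be the degree of the proper map $u|_U$. The Euler characteristic of $U$ is at most $1$, so Riemann--Hurwitz gives $e\le1+\sum_{z\in U}(e_z-1)$. As $U$ meets $P$, it follows that $e\le\sum_{z\in P\cap U}e_z$.

At most $e$ tiles in $U$ lie over the same square of the $u$-plane as $\Delta$. Summing over the components, the number of our tiles over that square is at most
\[
\sum_{z\in P:\ |u(z)-u_\Delta|<\Lambda\ell}e_z .
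\]
Each $z\in P$ occurs for $O(\Lambda^2)$ squares of the $u$-plane, and the lemma follows.
\end{proof}

\begin{proof}[Proof of (iii)]
The matrix $B=A_\theta^{-1}A_{\theta'}$ is lower triangular, with $R^{-1}\le|B_{jj}|\le R$. Put $B_{00}=1$. From \eqref{eq:A}, $\gamma_2^{[1]}=u$ and $\phi_2=1$ we get
\[
\frac{B_{21}}{B_{11}}=\frac{u_{\theta'}-u_\theta}{\ell_\theta},\qquad
\frac{B_{22}}{B_{11}}=\frac{\ell_{\theta'}}{\ell_\theta},\qquad
\frac{B_{jj}}{B_{j-1,j-1}}=\frac{\ell_{\theta'}\,\phi_j(u_{\theta'})}{\ell_\theta\,\phi_j(u_\theta)} .
\]
Hence
\[
|u_{\theta'}-u_\theta|\le R^2\ell_\theta,\qquad
R^{-2}\le\ell_{\theta'}/\ell_\theta\le R^2,\qquad
R^{-4}\le|\phi_j(u_{\theta'})/\phi_j(u_\theta)|\le R^4 .
\]
Let $\ell$ be the least power of two with $\ell\ge R^2\ell_\theta$. If the tile of $\theta'$ has side at least $\ell$, it has a subsquare of side $\ell$ containing $\theta'$. That subsquare lies over one of $O(1)$ squares of the $u$-plane. So there are $O(\deg u)=O(n)$ such tiles.

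For the remaining tiles there are $O(\log R)$ possible side lengths, and $O(\log R)$ possible values of each $k_j$. Now apply Lemma \ref{lem:schottky}.
\end{proof}

\section{Uniform restriction for complex curves}\label{sec:analysis}

Until Section \ref{sec:end} we assume $d\ge3$.

\subsection{Three elementary lemmas}

The first two lemmas will also be used for real curves.

\begin{lemma}\label{lem:greedy}
Let $\cP_0,\dots,\cP_m=\{X\}$ be finite measurable partitions of $X$, each member of $\cP_{j+1}$ being a union of at most four members of $\cP_j$. Let $M$ be a positive integer and $\nu$ a complex measure. Suppose that $|\nu(X)|>\beta$ and that $|\nu(I)|\le\beta/(2M)$ for all $I\in\cP_0$. Then for some $j$ at least $M$ members of $\cP_j$ satisfy
\[
|\nu(I)|\ge\beta_j:=\frac{\beta}{16M(j+1)^2}.
\]
\end{lemma}

\begin{proof}
Suppose not. Descend from $X$. At each level, among the children of the sets kept so far, keep the $M$ with the largest $|\nu(I)|$, or all of them if there are fewer. At most $3M$ sets are discarded from $\cP_j$, and each has $|\nu(I)|<\beta_j$. Hence $|\nu(X)|\le\beta/2+3M\sum_j\beta_j<\beta$, a contradiction.
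\end{proof}

\begin{lemma}\label{lem:sum}
Let $(F_a)$ be a finite family of functions, let $b_a\geq0$, $b=\sum b_a$ and $n\ge1$. Put $\cN_\beta(x)=\#\{a:|F_a(x)|>\beta\}$. Suppose that for all $\beta>0$ and $t\ge1$,
\begin{align}
|\{|F_a|>\beta\}|&\lesssim\beta^{-Q}b_a,\label{eq:one}\\
|\{\cN_\beta\ge tn\}|&\lesssim t^{-4Q}n^{-1}\beta^{-Q}b.\label{eq:many}
\end{align}
Then $\|\sum_aF_a\|_{L^{Q,\infty}}^Q\lesssim n^Db$.
\end{lemma}

Note that \eqref{eq:one} implies \eqref{eq:many} for bounded $t$, by Chebyshev's inequality.

\begin{proof}
Fix $\alpha>0$ and put $\beta=\alpha/n$. By \eqref{eq:one}, the function $\sum_a|F_a|1_{\{|F_a|>\beta\}}$ has integral $O(\beta^{1-Q}b)$. So it exceeds $\alpha$ on a set of measure $O(n^D\alpha^{-Q}b)$.

The other terms contribute at most $\sum_{i\ge1}2^{1-i}\beta\,\cN_{2^{-i}\beta}$. This is at most $5\alpha$ unless $\cN_{2^{-i}\beta}\ge2^{i/2}n$ for some $i$. By \eqref{eq:many}, that happens on a set of measure
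\[
\lesssim\sum_{i\ge1}2^{-2Qi}n^{-1}(2^{-i}\beta)^{-Q}b\lesssim n^D\alpha^{-Q}b.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:planch}
Let $\gamma^i:\tau_i\to\C^d$, $1\le i\le d$, be holomorphic curves on planar squares. Put
$J(w)=\det((\gamma^1)'(w_1),\dots,(\gamma^d)'(w_d))$.
Suppose that $|J-J_0|\le|J_0|/2$ on $\prod\tau_i$ for some constant $J_0\ne0$. Then
\[
\int_{\C^d}\prod_{i=1}^d\Big|\int_{\tau_i}e^{2\pi i x\cdot\gamma^i}h_i\,dw_i\Big|^2dx\le4|J_0|^{-2}\prod_{i=1}^d\|h_i\|_2^2 .
\]
\end{lemma}

\begin{proof}
Let $\Sigma(w)=\sum\gamma^i(w_i)$. Then $\Sigma(w)-\Sigma(\tilde w)=\sum(w_i-\tilde w_i)y_i$, where $y_i$ is the average of $(\gamma^i)'$ over the segment from $\tilde w_i$ to $w_i$. The determinant $\det(y_1,\dots,y_d)$ is an average of $J$, so it is not zero. Thus $\Sigma$ is injective. Its real Jacobian is $|J|^2$. Change variables and apply Plancherel's theorem.
\end{proof}

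\subsection{Uniform local restriction}\label{sec:local}

The plane is a union of four quadrants, each an increasing union of dyadic squares. So it suffices to prove \eqref{eq:dual} for a simple function $f$ supported in finitely many tiles over a single square $\Box$.

An \emph{atom} is a pair $a=(\Delta,H)$, where $\Delta$ is a tile and $H\in2^{\Z}$. Put
\[
f_a=f\,1_{\Delta\cap\{H/2<|f|\le H\}},\qquad m_a(X)=\int_X|f_a|\,d\lambda,\qquad b_a=H^Dm_a(\Delta).
\]
Then $f=\sum f_a$ and $b=\sum b_a\sim\|f\|_{L^Q(\lambda)}^Q$. We shall verify \eqref{eq:one} and \eqref{eq:many} for $F_a=\E f_a$.

Choose $\Lambda=\Lambda(d)\geq 4$ with the following property. On a product of $d$ unit squares whose centers are $\Lambda$-separated, the ratio of $v$ to its value at the centers is within $1/10$ of $1$. Choose $M=M(d)$ so that any $M$ points of $\Z^2$ include $d$ that are $\Lambda$-separated.

Fix $\beta>0$. If $H\lambda(\Delta)\le\beta/(2M)$, then $|\E f_a|\le\beta$ and we discard the atom. Otherwise, subdivide $\Delta$ until the first generation in which every square has $H\lambda(\theta)\le\beta/(2M)$. We call these the \emph{Knapp squares} of $a$, and regard them as labeled by $a$. By Theorem \ref{thm:partition}(ii) they satisfy
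\[
\lambda(\theta)\sim\beta/H,\qquad|\det A_\theta|^{-2}\sim V_a:=(H/\beta)^D .
\]
Note that
\begin{equation}\label{eq:budget}
V_a\,m_a(\Delta)/\beta=\beta^{-Q}b_a .
\end{equation}

For the atom $a$ we measure lengths in the coordinate $w$ in which its Knapp squares have side $1$. Then $f_a\,d\lambda=h\,dw$ with $|h|\lesssim\beta$. For a subsquare $\tau\subset\Delta$ we write $E_\tau=\E(f_a1_\tau)$. We have
\begin{equation}\label{eq:L2}
\int_\tau|h|^2dw\lesssim\beta\,m_a(\tau)\lesssim\beta^2|\tau| .
\end{equation}

Let $K\ge2$ be a parameter. Let $\delta$ be the largest power of two not exceeding $K^{-C_0}$, where $C_0=C_0(d)$ will be fixed in Lemma \ref{lem:pair}. Put $\beta_*=c\beta\delta^2K^{-3}$, with $c=c(d)$ small.

\begin{defi}
A \emph{frame} at a Knapp square $\theta$ of $a$ is a $d$-tuple of dyadic squares $\tau_i\subset\Delta$ of side $\delta$, whose centers are $1$-separated and lie within $3K$ of the center of $\theta$. Let $G_\theta$ be the set of $x$ such that $\min_i|E_{\tau_i}(x)|\ge\beta_*$ for some frame at $\theta$. Let $\Theta_a$ be the set of Knapp squares of $a$ with $m_a(\theta)\ge\beta_*$.
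\end{defi}

By \eqref{eq:budget},
\begin{equation}\label{eq:Theta}
V_a\,\#\Theta_a\le K^{O(1)}\beta^{-Q}b_a .
\end{equation}

\begin{prop}\label{prop:local}
The estimate \eqref{eq:one} holds. Moreover, the set
\[
Y_a=\{|\E f_a|>\beta\}\setminus\bigcup_{\theta\in\Theta_a}G_\theta
\]
has measure $O(K^{-1/d}\beta^{-Q}b_a)$.
\end{prop}

\begin{proof}
Suppose that $|\E f_a(x)|>\beta$. Apply Lemma \ref{lem:greedy} to $d\nu=e^{2\pi ix\cdot\gamma}f_a\,d\lambda$, with $\cP_j$ the partition of $\Delta$ into squares of side $2^j$. We obtain $j\ge0$ and squares $\tau_1,\dots,\tau_d\in\cP_j$ with $|E_{\tau_i}(x)|\ge\beta_j$. We can choose them so that their lower left corners are $2^jz_i$, where the points $z_i\in\Z^2\subset\C$ are $\Lambda$-separated.

Fix such a tuple. By Theorem \ref{thm:partition}(ii), Lemma \ref{lem:planch} applies with $|J_0|^{-2}\sim V_a4^{-jd(d-1)/2}|v(z)|^{-2}$. By \eqref{eq:L2} and Chebyshev's inequality,
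\begin{equation}\label{eq:tuple}
\big|\{\min_i|E_{\tau_i}|\ge\beta_j\}\big|\lesssim(j+1)^{4d}\,4^{-j(d-1)(d-2)/2}\,|v(z)|^{-2}\,V_a\,m_a(\tau_1)/\beta .
\end{equation}
Since $d\ge3$, the power of $4$ here is at most $4^{-j}$.

We claim that for fixed $z_1$ and any $T>0$, summing over tuples of distinct lattice points,
\begin{equation}\label{eq:lattice}
\sum_{\operatorname{diam}(z)\ge T}|v(z)|^{-2}\lesssim T^{-1/d}.
\end{equation}
Since $d\ge3$, we have $|v(z)|\ge\prod_{i\in\Z/d\Z}|z_i-z_{i+1}|$, and one of these factors is at least $T/d$. So the sum is $O(T^{-1/d}\psi^{*d}(0))$, where $\psi(z)=|z|^{-2+1/d}1_{z\ne0}$. As $\psi\in\ell^{d/(d-1)}(\Z^2)$, Young's inequality proves \eqref{eq:lattice}.

Summing \eqref{eq:tuple} over all $j$ and all tuples, and using \eqref{eq:budget}, gives \eqref{eq:one}. The tuples with $2^j\operatorname{diam}(z)>K$ contribute only
\[
\lesssim\sum_{j\ge0}(j+1)^{4d}4^{-j}(2^j/K)^{1/d}\,\beta^{-Q}b_a\lesssim K^{-1/d}\beta^{-Q}b_a .
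\]

Finally, suppose that the tuple attached to $x$ has $2^j\operatorname{diam}(z)\le K$. Then $\beta_j\gtrsim\beta/K$, and each $\tau_i$ consists of at most $(K/\delta)^2$ squares of side $\delta$. One of them, $\tilde\tau_i$, has $|E_{\tilde\tau_i}(x)|\ge\beta_*$. These squares form a frame at the Knapp square $\theta$ containing $\tilde\tau_1$. Also $m_a(\theta)\ge|E_{\tilde\tau_1}(x)|\ge\beta_*$. Hence $x\notin Y_a$.
\end{proof}

\subsection{Almost orthogonality}\label{sec:orth}

The level $\beta$ remains fixed. For Knapp squares $\theta,\theta'$ of atoms $a,a'$, put
\[
\rho(\theta,\theta')=\|A_\theta^{-1}A_{\theta'}\| .
\]

\begin{lemma}\label{lem:pair}
If $C_0$ is large enough, then $|G_\theta\cap G_{\theta'}|\le K^{O(1)}V_a\,\rho(\theta,\theta')^{-2}$.
\end{lemma}

\begin{proof}
There are $K^{O(1)}$ frames at each square, so we may fix a frame $(\tau_i)$ at $\theta$ and a frame $(\tau_i')$ at $\theta'$. Let $X$ be the matrix whose columns are the values of $\Gamma_\theta'$ at the centers of the $\tau_i$. Define $X'$ in the same way from $\theta'$. In this proof $C_1$ and $C_2$ depend on $d$ but not on $C_0$.

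By Theorem \ref{thm:partition}, $\|X\|\lesssim K^{d-1}$ and $|\det X|\gtrsim1$, and the same holds for $X'$. So $X$, $X'$ and their inverses have norm at most $K^{O(1)}$, with exponents independent of $C_0$. Let $B=A_\theta^{-1}A_{\theta'}$. Then some entry of $X^{-1}BX'$, say the $(i,k)$ entry, has modulus at least $K^{-C_1}\|B\|$.

Replace $\tau_i$ by $\tau_k'$ in the first frame, and let $J$ be the Jacobian of this mixed tuple. Let $J_0$ be its value at the centers. By Cramer's rule,
\[
|J_0|\gtrsim K^{-C_1}\|B\|\,|\det A_\theta| .
\]
By Theorem \ref{thm:partition}(i) and multilinearity,
\[
|J-J_0|\le\delta K^{C_2}\|B\|\,|\det A_\theta|
\]
on the product of the squares. For $C_0$ large this is at most $|J_0|/2$.

Now Lemma \ref{lem:planch} and \eqref{eq:L2} apply. The set where all $d$ functions of the mixed tuple have modulus at least $\beta_*$ has measure
\[
\lesssim(\beta/\beta_*)^{2d}|J_0|^{-2}\le K^{O(1)}V_a\|B\|^{-2}.\qedhere
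\]
\end{proof}

To sum this bound we orient each pair. Write $\theta'\preceq\theta$ if $B=A_\theta^{-1}A_{\theta'}$ satisfies
\[
|B_{11}|\le|\det B|^2 .
\]
Exchanging $\theta$ and $\theta'$ inverts both sides. So at least one of $\theta'\preceq\theta$ and $\theta\preceq\theta'$ always holds.

\begin{lemma}\label{lem:count}
Fix a Knapp square $\theta$ and $R\ge2$. The Knapp squares $\theta'\preceq\theta$ with $\rho(\theta,\theta')\le R$ belong to $O(n(\log R)^{d+2})$ atoms, and each atom has $O(R^{5/3})$ of them. Consequently
\begin{equation}\label{eq:tail}
\sum_{\theta'\preceq\theta,\ \rho(\theta,\theta')>R}\rho(\theta,\theta')^{-2}\lesssim nR^{-1/4}.
\end{equation}
\end{lemma}

\begin{proof}
Let $T=|\det B|$. As $B$ is triangular, $T\le|B_{11}|R^{d-1}\le T^2R^{d-1}$. Hence
\[
R^{1-d}\le T\le R^d,\qquad\|B^{-1}\|\le R^{d-1}/T\le R^{2d-2}.
\]
By Theorem \ref{thm:partition}(iii), there are $O(n(\log R)^{d+1})$ possibilities for the tile of $\theta'$. Since $T^2\sim(H/H')^D$, there are $O(\log R)$ possibilities for the height $H'$ of its atom.

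Now fix an atom containing $m$ such squares. They all have the same value of $T$, up to constants. If $m$ is large, we can choose $\theta_1,\dots,\theta_d$ among them with centers at mutual distance $\gtrsim m^{1/2}$. The value of $d\gamma/dw$ at the center of $\theta_i$ is $A_{\theta_i}e_1$. So by Theorem \ref{thm:partition}(ii), the matrix with columns $A_\theta^{-1}A_{\theta_i}e_1$ has determinant of modulus $\gtrsim Tm^{d(d-1)/4}$.

All entries of this matrix have modulus at most $R$. Those in the first row have modulus $\lesssim\min(R,T^2)\le TR^{1/2}$. Therefore $m^{d(d-1)/4}\lesssim R^{d-1/2}$. For $d\ge3$ this gives $m\lesssim R^{5/3}$. Summing over dyadic ranges of $\rho$ gives \eqref{eq:tail}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:dual}]
By Proposition \ref{prop:local} and Lemma \ref{lem:sum}, it remains to prove \eqref{eq:many} for large $t$. Choose
\[
K=t^{4dQ},\qquad R=\exp\big(c'\,t^{1/(d+2)}\big),
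\]
with $c'=c'(d)$ small. By Proposition \ref{prop:local}, the points lying in at least $tn/2$ of the sets $Y_a$ have measure $O(t^{-4Q}n^{-1}\beta^{-Q}b)$.

Let $x$ be any other point with $\cN_\beta(x)\ge tn$. Then there are $m\ge tn/2$ atoms $a$ for which we can choose $\theta_a\in\Theta_a$ with $x\in G_{\theta_a}$. At least $m^2/2$ ordered pairs $(a,a')$ satisfy $\theta_{a'}\preceq\theta_a$. By Lemma \ref{lem:count}, the number of these with $\rho(\theta_a,\theta_{a'})\le R$ is $O(mn(\log R)^{d+2})$. This is at most $m^2/4$ if $c'$ is small. So at least $m^2/4\ge n^2$ of the pairs have $\rho(\theta_a,\theta_{a'})>R$.

By Lemma \ref{lem:pair}, \eqref{eq:tail} and \eqref{eq:Theta}, the set of such $x$ has measure at most
\[
n^{-2}\sum_a\sum_{\theta\in\Theta_a}\ \sum_{\theta'\preceq\theta,\ \rho(\theta,\theta')>R}|G_\theta\cap G_{\theta'}|
\le K^{O(1)}R^{-1/4}\,n^{-1}\beta^{-Q}b .
\]
Since $R$ grows faster than any power of $t$, we have $K^{O(1)}R^{-1/4}\lesssim t^{-4Q}$. This proves \eqref{eq:many}.
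\end{proof}

\subsection{The remaining exponents}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
Let $d\ge3$. Apply real interpolation, with parameter $p_d/q$, between the trivial bound $\E:L^1\to L^\infty$ and \eqref{eq:dual}. It follows that $\E$ maps $L^{q'}(\lambda)$ to $L^{p',q'}\subset L^{p'}$ with norm $O(n^{1/q})$. This is dual to (a).

Let $d=2$. The map $\gamma$ is generically $e$-to-one onto an irreducible plane curve $X$ of degree at most $2N/e$. Applying B\'ezout's theorem to $X$ and $\xi-X$, we see that almost every $\xi$ has at most $4N^2$ representations $\gamma(z_1)+\gamma(z_2)$. In the coordinate $u$,
\[
\gamma'=\phi_1\cdot(1,u),\qquad d\lambda=|\phi_1|^{4/3}du,\qquad J_\gamma=\phi_1(u_1)\phi_1(u_2)(u_2-u_1).
\]
Let $s=(p'/2)'\in(1,2)$, so that $s/q'=(3-s)/2$. The Hausdorff--Young inequality and a change of variables give
\[
\|\E f\|_{p'}^{2s}\lesssim N^{2(s-1)}\iint\frac{F(u_1)F(u_2)}{|u_1-u_2|^{2(s-1)}}\,du_1du_2,\qquad
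F(u)=\sum_{\text{sheets over }u}\big(|f|^{q'}|\phi_1|^{4/3}\big)^{s/q'}.
\]
By the Hardy--Littlewood--Sobolev inequality the integral is $O(\|F\|_{q'/s}^2)$. There are $O(n)$ sheets, so H\"older's inequality gives $\|F\|_{q'/s}\lesssim n^{1-s/q'}\|f\|_{L^{q'}(\lambda)}^s$. Altogether $\|\E f\|_{p'}\lesssim n^{1/q}\|f\|_{L^{q'}(\lambda)}$.
\end{proof}

\section{Uniform restriction for convex curves}\label{sec:real}

We now prove Theorem \ref{thm:real}. Cutting $I$ at the zeros of the $W_k$ reduces us to $N=1$. After changing the signs of some coordinates, all the $W_k$ are positive. We call such a curve \emph{positive}. By monotone convergence we may restrict to a compact subinterval, still called $I$.

\subsection{A Jacobian inequality}

Write $\gamma'=\phi\cdot(1,\eta)$, where $\phi=W_1$. The curve $\eta$ in $\R^{d-1}$ is again positive, because its minors are $W_{k+1}/\phi^{k+1}$. Let $\sigma$ be its affine measure. Subtracting consecutive columns gives, for $t_1<\dots<t_d$,
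\begin{equation}\label{eq:iter}
J_\gamma(t)=\prod_{i=1}^d\phi(t_i)\int_{t_1}^{t_2}\!\cdots\int_{t_{d-1}}^{t_d}J_\eta(y)\,dy_{d-1}\cdots dy_1 .
\end{equation}
By induction, $J_\gamma>0$ on increasing tuples.

For an interval $I'\subset I$, consider the convex body $Z_\gamma(I')=\{\int_{I'}h\gamma'\,dt:0\le h\le1\}$. We use two standard facts about mixed volumes \cite{Sch}. The first is the formula for zonoids, and the second follows from the Alexandrov--Fenchel inequality:
\begin{equation}\label{eq:AF}
V(Z_\gamma(I_1),\dots,Z_\gamma(I_d))=\frac1{d!}\int_{I_1\times\dots\times I_d}|J_\gamma|,\qquad
V(K_1,\dots,K_d)^d\ge\prod_{i=1}^d|K_i| .
\end{equation}

Let $r=(d+1)/2$ and $\omega=W_d^{1/D}$, so that $d\lambda=\omega\,dt$. On increasing tuples define the measure
\[
d\Omega=J_\gamma(t)^{1-r'}\prod_{i=1}^d\omega(t_i)^{r'}\,dt .
\]

\begin{prop}\label{prop:jac}
Let $\gamma$ be a positive curve in $\R^d$.
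\begin{enumerate}
\item[(a)] If $d\ge2$, then $\lambda(I')^D\lesssim|Z_\gamma(I')|$ for every interval $I'\subset I$.
\item[(b)] If $d\ge3$, then $J_\gamma(t)\gtrsim\prod_{i=1}^d\phi(t_i)\prod_{i=1}^{d-1}\sigma([t_i,t_{i+1}])^{d/2}$ for increasing $t$.
\item[(c)] Let $d\ge3$ and let $I$ be partitioned into $m$ intervals. The increasing tuples whose entries lie in $d$ distinct intervals have $\Omega$-measure $O(m)$.
\end{enumerate}
\end{prop}

Part (a) is an affine isoperimetric inequality of the kind studied by Oberlin \cite{Ob1}. We include its proof because it is part of the induction.

\begin{proof}
\emph{Part (a) for $d=2$.} After a linear map of determinant one, $Z=Z_\gamma(I')$ lies in a disc of radius $O(|Z|^{1/2})$. The perimeter of $Z$ is twice the length of the arc, so this length is $O(|Z|^{1/2})$. The total curvature is at most $\pi$, since $\gamma'$ turns monotonically within a half-plane. Affine measure is arclength weighted by the cube root of the curvature. H\"older's inequality therefore gives $\lambda(I')\lesssim|Z|^{1/3}$.

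\emph{Part (a) in dimension $d-1$ implies (b).} By \eqref{eq:AF}, the integral in \eqref{eq:iter} is
\[
\gtrsim\prod_{i=1}^{d-1}|Z_\eta([t_i,t_{i+1}])|^{1/(d-1)}\gtrsim\prod_{i=1}^{d-1}\sigma([t_i,t_{i+1}])^{d/2}.
\]

\emph{Part (b) implies (c).} Put $\kappa=1/(d-1)$. Then $r'-1=2\kappa$ and $\omega^{r'}dt=\phi^{2\kappa}d\sigma$. Let $x$ be the parameter with $dx=d\sigma$. By (b), the measure in question is
\[
\lesssim\int\Psi\,dx,\qquad\Psi(x)=\prod_{i=1}^{d-1}\psi(x_i,x_{i+1}).
\]
Here $\psi(x,y)=(y-x)^{-1-\kappa}$ if $x<y$ lie in distinct intervals, and $\psi=0$ otherwise.

Let $\delta_-(x)$ and $\delta_+(x)$ be the distances from $x$ to the left and right ends of its interval. Then
\[
\int\psi(x,y)\,dx\lesssim\delta_-(y)^{-\kappa},\qquad\int\psi(x,y)\,dy\lesssim\delta_+(x)^{-\kappa}.
\]
For $2\le j\le d-1$ put
\[
\Psi_j=\Psi\cdot\delta_-(x_j)^{-(d-j)\kappa}\,\delta_+(x_j)^{-(j-1)\kappa}\prod_{i=2}^j\delta_-(x_i)^\kappa\prod_{i=j}^{d-1}\delta_+(x_i)^\kappa .
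\]
Integrate in the order $x_1,\dots,x_{j-1}$, and then $x_d,\dots,x_{j+1}$. Each integration cancels one factor of the last two products. Hence
\[
\int\Psi_j\lesssim\int\delta_-(x)^{-(d-j)\kappa}\,\delta_+(x)^{-(j-1)\kappa}\,dx\lesssim m .
\]
Indeed, $(d-j)\kappa$ and $(j-1)\kappa$ are less than $1$ and have sum $1$, so every interval contributes the same finite Beta integral.

In the product $\prod_{j=2}^{d-1}\Psi_j$ all the weights cancel, leaving $\Psi^{d-2}$. H\"older's inequality gives $\int\Psi\lesssim m$.

\emph{Part (c) implies (a) in dimension $d$.} Split $I'$ into intervals $I_1<\dots<I_d$ of equal $\lambda$-measure. By H\"older's inequality, (c) and \eqref{eq:AF},
\[
(\lambda(I')/d)^d\le\Big(\int_{I_1\times\dots\times I_d}J_\gamma\Big)^{1/r}\,\Omega(I_1\times\dots\times I_d)^{1/r'}\lesssim|Z_\gamma(I')|^{1/r}.
\]
Since $dr=D$, this closes the induction.
\end{proof}

\subsection{The endpoint estimate}

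Let $I_1<\dots<I_d$ be nonoverlapping intervals. The map $t\mapsto\sum\gamma(t_i)$ is injective on the interior of $\prod I_i$. This follows from the averaging argument of Lemma \ref{lem:planch}, because $J_\gamma>0$ there.

Suppose that $|h_i|\le H_i1_{I_i}$. Since $r\ge2$, the Hausdorff--Young inequality gives $\|\prod\E h_i\|_r\le\Omega(\prod I_i)^{1/r'}\prod H_i$. Also $r/r'\ge1$, and $\Omega(\prod I_i)\lesssim1$ by Proposition \ref{prop:jac}(c). Therefore
\begin{equation}\label{eq:multi}
\int\prod_{i=1}^d|\E h_i|^r\lesssim\Omega(I_1\times\dots\times I_d)\prod_{i=1}^dH_i^r .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:real}]
By duality it suffices to show that $\|\E f\|_{L^{Q,\infty}}\lesssim\|f\|_{L^Q(\lambda)}$ for simple $f$. Put
\[
f_k=f1_{\{2^{k-1}<|f|\le2^k\}},\qquad m_k=\int|f_k|\,d\lambda,\qquad b_k=2^{kD}m_k .
\]
We apply Lemma \ref{lem:sum} to the functions $\E f_k$, with $n=1$.

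Fix $\beta$ and let $M=2d$. Let $\cP_{k,0}$ partition $I$ into consecutive intervals of mass $\beta/(2M)$ for the measure $|f_k|\,d\lambda$; the last may have less. Obtain $\cP_{k,j+1}$ from $\cP_{k,j}$ by merging consecutive pairs. If $\cP_{k,j}$ has more than one member, it has $O(2^{-j}m_k/\beta)$ members.

Let $G_{k,j}$ be the set where $|\E(f_k1_{I'})|\ge\beta_j$ for at least $2d$ intervals $I'\in\cP_{k,j}$. By Lemma \ref{lem:greedy}, $\{|\E f_k|>\beta\}\subset\bigcup_jG_{k,j}$. Sum \eqref{eq:multi} over increasing tuples of distinct members of $\cP_{k,j}$, and use Proposition \ref{prop:jac}(c). This gives
\begin{equation}\label{eq:G}
|G_{k,j}|\lesssim(j+1)^{2D}2^{-j}\beta^{-Q}b_k .
\end{equation}
Summing over $j$ proves \eqref{eq:one}.

Now let $l<k$ and $x\in G_{k,j}\cap G_{l,j'}$. Take two of the intervals of $\cP_{l,j'}$ on which $f_l$ has a large extension at $x$, and a point separating them. At least $d-1$ of the corresponding $2d$ intervals of $\cP_{k,j}$ lie on the same side of this point. Combine them with the interval of $\cP_{l,j'}$ on the other side. We obtain a nonoverlapping $d$-tuple of intervals in which the one from $\cP_{l,j'}$ comes first or last.

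For each of these two positions, the boxes that can arise are essentially disjoint. Up to null sets, they consist of tuples whose entries lie in distinct members of $\cP_{k,j}$. Their total $\Omega$-measure is thus $O(2^{-j}m_k/\beta)$. By \eqref{eq:multi},
\[
|G_{k,j}\cap G_{l,j'}|\lesssim\big((j+1)(j'+1)\big)^{2D}\,2^{-(k-l)r}\,2^{-j}\beta^{-Q}b_k .
\]
Take the geometric mean of this and the bound \eqref{eq:G} for $G_{l,j'}$, and sum over $j$ and $j'$. Since $r\ge2$, we get
\[
|\{|\E f_k|>\beta,\ |\E f_l|>\beta\}|\lesssim2^{-|k-l|}\beta^{-Q}(b_kb_l)^{1/2}.
\]
If $\cN_\beta(x)\ge t\ge2$, then two of the indices counted at $x$ differ by at least $t-1$. Hence $|\{\cN_\beta\ge t\}|\lesssim2^{-t}\beta^{-Q}\sum_k b_k$, which implies \eqref{eq:many}. As $\sum_kb_k\sim\|f\|_{L^Q(\lambda)}^Q$, Lemma \ref{lem:sum} completes the proof.
\end{proof}

\begin{thebibliography}{BCSS89}

\bibitem[BH14]{BH} J.-G. Bak and S. Ham, Restriction of the Fourier transform to some complex curves, \emph{J. Math. Anal. Appl.} 409 (2014), 1107--1127.

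\bibitem[BOS08]{BOS2} J.-G. Bak, D. Oberlin and A. Seeger, Restriction of Fourier transforms to curves, II: some classes with vanishing torsion, \emph{J. Aust. Math. Soc.} 85 (2008).

\bibitem[BOS09]{BOS1} J.-G. Bak, D. Oberlin and A. Seeger, Restriction of Fourier transforms to curves and related oscillatory integrals, \emph{Amer. J. Math.} 131 (2009).

\bibitem[BOS13]{BOS3} J.-G. Bak, D. Oberlin and A. Seeger, Restriction of Fourier transforms to curves: an endpoint estimate with affine arclength measure, \emph{J. Reine Angew. Math.} 682 (2013), 167--205.

\bibitem[BCSS89]{BCSS} W. Beckner, A. Carbery, S. Semmes and F. Soria, A note on restriction of the Fourier transform to spheres, \emph{Bull. London Math. Soc.} 21 (1989).

\bibitem[BG11]{BG} J. Bourgain and L. Guth, Bounds on oscillatory integral operators based on multilinear estimates, \emph{Geom. Funct. Anal.} 21 (2011).

\bibitem[CFW17]{CFW} X. Chen, D. Fan and L. Wang, Restriction of the Fourier transform to some oscillating curves, arXiv:1701.00477.

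\bibitem[Chr85]{Ch} M. Christ, On the restriction of the Fourier transform to curves: endpoint results and the degenerate case, \emph{Trans. Amer. Math. Soc.} 287 (1985).

\bibitem[dDP20]{dD} J. de Dios Pont, A geometric lemma for complex polynomial curves with applications in Fourier restriction theory, arXiv:2003.14140.

\bibitem[dDP23]{dDthesis} J. de Dios Pont, \emph{Part I: Uniform estimates for operators involving polynomial curves. Part II: Decoupling estimates for fractal and product sets}, Ph.D. thesis, UCLA.

\bibitem[DW10]{DW} S. Dendrinos and J. Wright, Fourier restriction to polynomial curves I: a geometric inequality, \emph{Amer. J. Math.} 132 (2010).

\bibitem[Dru85]{Dr} S. W. Drury, Restrictions of Fourier transforms to curves, \emph{Ann. Inst. Fourier} 35 (1985), 117--123.

\bibitem[HL14]{HL} S. Ham and S. Lee, Restriction estimates for space curves with respect to general measures, arXiv:1303.6562.

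\bibitem[Mea20]{Me} C. Meade, Uniform convolution and Fourier restriction estimates for complex polynomial curves in $\C^3$, arXiv:2012.09651.

\bibitem[Obe03]{Ob1} D. Oberlin, Affine dimension: measuring the vestiges of curvature, \emph{Michigan Math. J.} 51 (2003).

\bibitem[Obe08]{Ob2} D. Oberlin, A uniform estimate for Fourier restriction to simple curves, arXiv:0811.1349.

\bibitem[P\'ol22]{Po} G. P\'olya, On the mean-value theorem corresponding to a given linear homogeneous differential equation, \emph{Trans. Amer. Math. Soc.} 24 (1922).

\bibitem[Sch14]{Sch} R. Schneider, \emph{Convex Bodies: The Brunn--Minkowski Theory}, 2nd ed., Cambridge University Press, 2014.

\bibitem[Sj\"o74]{Sj} P. Sj\"olin, Fourier multipliers and estimates of the Fourier transform of measures carried by smooth curves in $\R^2$, \emph{Studia Math.} 51 (1974).

\bibitem[Sto16]{St} B. Stovall, Uniform estimates for Fourier restriction to polynomial curves in $\R^d$, \emph{Amer. J. Math.} 138 (2016).

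\bibitem[Wri20]{Wr} J. Wright, A theory of complex oscillatory integrals: a case study, arXiv:2012.11256.

\end{thebibliography}

\end{document}
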